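\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\divo}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CC}{\mathbb C}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Xc}{\mathcal X}
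\newcommand{\Fc}{\mathcal F}
\newcommand{\Lc}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\df}{{\rm def}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\begin{center}
{\Large The Elastic Far-Field of a Crystalline Defect\\[1mm] at Positive Temperature}\\[5mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider a point defect or a screw dislocation in an anharmonic lattice in thermal equilibrium. The displacements are vector-valued, and the interaction is a smooth many-body potential of finite range that satisfies lattice stability at every strain. We prove that the thermal averages of the strain, the stress and other local observables have asymptotic expansions to all orders, in powers of the distance to the core and of its logarithm. The leading term is the classical elastic field, formed with the isothermal elastic constants. Covariances in the defect-free crystal have expansions of the same kind. The temperature, the anharmonicity and the strength of the core are not assumed to be small.
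\end{abstract}

\section{Introduction}
The long-range elastic field of a lattice defect governs its interaction with other defects and supplies boundary conditions for atomistic simulations. Its description by continuum linear elasticity (CLE) is classical \cite{E56}. At zero temperature, where the atoms rest in a mechanical equilibrium, this description has a firm basis. Ehrlacher, Ortner and Shapeev \cite{EOS16} proved decay estimates for the equilibrium. Braun, Hudson and Ortner \cite{BHO22} then expanded it to arbitrary order around point defects and screw dislocations. Numerical consequences are developed in \cite{BOWZ25}, and cracks are studied in \cite{BB24}.

In a real crystal the atoms vibrate, and the quantity of interest is a thermal average. The usual practice is to keep the elastic formulas and insert temperature-dependent constants. The outlook of \cite{BHO22} asks whether the far-field expansion extends to statistical mechanics. It suggests the harmonic approximation as a starting point and leaves nonlinear models open.

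Two lines of earlier work bear on this question. For crystals with defects, the thermodynamic limit has been analysed in one dimension \cite{SL14,DDO16}, and in higher dimensions within the harmonic approximation \cite{BDO20}. Crystals without defects are studied under the name of gradient Gibbs measures. For scalar fields with uniformly convex potentials, the scaling limit is Gaussian \cite{NS97}, gradient covariances are $O(|x|^{-d})$ \cite{DD05}, and the limit is determined by the Hessian of the free energy \cite{AW22}. Renormalisation group methods cover small perturbations of the harmonic crystal, including non-convex and vectorial ones \cite{GK80,BY90,ABKM19}. The leading asymptotics of covariances were obtained in that regime by Hilger \cite{H20}, and for the low-temperature Villain model by Dario and Wu \cite{DW24}. To our knowledge, no expansion to all orders is available for such models, and the far field of a dislocation in an anharmonic Gibbs state has not been derived even to leading order.

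This paper proves the expansion to all orders, at every temperature, for both types of defect treated in \cite{BHO22}. For a point defect in dimension $d\ge2$ the mean displacement satisfies
\[
 \bar u(x)\sim u^{P}(x)+\sum_{j\ge1}\ \sum_{0\le q\le j/d}|x|^{1-d-j}\log^q|x|\;\varphi_{j,q}\big(x/|x|\big).
\]
Here $u^P$ is the CLE field of a force dipole $P$. The elastic constants are second derivatives of the bulk free energy, and $-P$ is the strain derivative of the formation free energy. Our main hypothesis is that the lattice stability condition of \cite{BHO22} holds at all strains. Every smooth potential that is stable in their sense satisfies it after a modification outside a neighbourhood of the reference state.

\subsection{Methodology}
At zero temperature the strain is small far from the core, so the potential can be Taylor expanded. At positive temperature the strain fluctuates by the same amount everywhere, and the averaged force balance is not a closed equation. We therefore expand in the length scale. We suppress all fluctuations of wavelength larger than $L$, and follow the response of the crystal to an imposed strain as $L$ increases. There are three steps.
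\begin{itemize}
\item We show that the response of order $n$ grows at most like $L^{(n-1)\delta}$ for some $\delta<d/2$. For this we use a Langevin dynamics in which all wavelengths relax at comparable rates. It is a pathwise contraction in $\ell^r$ for some $r>2$, and $\delta=d/r$.
\item The response functions obey an exact hierarchy of differential equations in $L$. Each use of the hierarchy raises the order by at most two and gains a factor $L^{-d}$. Since $2\delta<d$, the rough bounds improve step by step until they are uniform in $L$. The dislocation is built up scale by scale within the same hierarchy.
\item Iterating the hierarchy further gives an expansion of each response function at small wave vectors. The far field is its Fourier transform.
\end{itemize}
The $\ell^r$ contraction rests on the interpolation idea of Meyers \cite{M63}, and the dynamics is known in physics as Fourier acceleration \cite{B85}. Conlon and Spencer \cite{CS14} used weighted singular integral estimates to bound third cumulants when the ellipticity ratio exceeds $1/2$. The hierarchy is the flow equation of Polchinski \cite{P84} in the form of Wetterich \cite{W93}; see \cite{BK87} for a rigorous use and \cite{KK92} for local observables in perturbation theory. What is new here is that a non-perturbative estimate closes the hierarchy at arbitrary coupling, also in the presence of a defect.

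\subsection{Outline}
In \S~\ref{sec:general} we introduce the model and state the results for the homogeneous crystal. The main results, Theorems~\ref{thm:point} and~\ref{thm:screw}, are stated in \S~\ref{sec:defects} and discussed in \S~\ref{sec:conclusions}. The first step above is carried out in \S~\ref{sec:response}, and the other two in \S~\ref{sec:flow}. The theorems are proved in \S~\ref{sec:proofs}.

\section{General Results}\label{sec:general}
\subsection{Models and Notation}
\paragraph{The atomistic energy.}
We work on $\Z^d$, $d\ge2$; other Bravais lattices reduce to this case by a linear change of variables. Let $\Rc\subset\Z^d\setminus\{0\}$ be a finite set containing the coordinate vectors, and let $E=(\R^N)^{\Rc}$. For $u:\Z^d\to\R^N$ we write $D_\rho u(x)=u(x+\rho)-u(x)$ and $Du(x)=(D_\rho u(x))_{\rho\in\Rc}\in E$. For a matrix $F\in\R^{N\times d}$ we write $\bar F=(F\rho)_{\rho\in\Rc}\in E$. The site potential is a function $V\in C^\infty(E)$ whose derivatives of each order $j\ge2$ are bounded.

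\paragraph{Lattice stability.}
We assume throughout that, for some $\lambda_0>0$,
\begin{equation}\label{eq:stab}
 \sum_{x\in\Z^d}\nabla^2V(A(x))[Dv(x),Dv(x)]\ge\lambda_0\|Dv\|_{\ell^2}^2
\end{equation}
for all $A:\Z^d\to E$ and all finitely supported $v$. For $A=0$ this is the stability condition of \cite{BHO22}. Condition \eqref{eq:stab} holds for uniformly convex $V$ of any ellipticity ratio, but $V$ itself need not be convex.

Suppose that a smooth potential $V_0$ is stable only at $A=0$. Let $V_2$ be its quadratic Taylor polynomial, and let $\zeta\in C_c^\infty(E)$ equal one near $0$. Then $V=V_2+\zeta(\cdot/\epsilon)(V_0-V_2)$ agrees with $V_0$ near $0$, and $\nabla^2V=\nabla^2V_0(0)+O(\epsilon)$ uniformly. Hence $V$ satisfies \eqref{eq:stab} for small $\epsilon$.

\paragraph{The Gibbs state.}
Fix an inverse temperature $\beta\in(0,\infty)$ and a macroscopic strain $F$, and let $Q_M=(-M/2,M/2]^d\cap\Z^d$. On the $M$-periodic displacements of mean zero we consider the probability measure
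\begin{equation}\label{eq:gibbs}
 \frac1{Z_M(F)}\exp\Big(-\beta\sum_{x\in Q_M}V(\eta(x))\Big)\,du,\qquad \eta=\bar F+Du,
\end{equation}
with expectation $\av{\cdot}_M$. A \emph{local function} is a smooth function of finitely many $\eta(x)$ whose derivatives all grow at most polynomially. An \emph{observable} is a function $O\in C^\infty(E)$ whose derivatives of each order $j\ge1$ are bounded. The components of the strain $\eta$ and of the stress $\nabla V(\eta)$ are examples. Enlarging $\Rc$ preserves \eqref{eq:stab}, so it is no restriction that observables and defect cores depend on a single stencil.

\begin{definition}\label{def:exp}
A function $f$ on $\Z^d$ has a \emph{far-field expansion of type $(\sigma,g)$} if there are smooth functions $\varphi_{j,q}$ on the unit sphere such that, for all $p,m\ge0$ and all large $|x|$,
\begin{align*}
 f(x)&=\sum_{j=0}^{p-1}\sum_{q=0}^{\lfloor j/g\rfloor}|x|^{-\sigma-j}\log^q|x|\;\varphi_{j,q}\big(x/|x|\big)+r_p(x),\\
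 |D^mr_p(x)|&\le C_{p,m}|x|^{-\sigma-p-m}\log^{\lfloor p/g\rfloor}|x|.
\end{align*}
Its \emph{leading term} is $|x|^{-\sigma}\varphi_{0,0}(x/|x|)$.
\end{definition}

\subsection{General Results for the Homogeneous Crystal}
We first define the constants that appear in the leading terms.

\begin{proposition}\label{prop:bulk}
The limit $\av{\Oc}=\lim_M\av{\Oc}_M$ exists for every local function $\Oc$, and so does
\[
 W_\beta(F)=-\lim_{M\to\infty}\frac1{\beta M^d}\log\frac{Z_M(F)}{Z_M(0)}.
\]
The functions $W_\beta$ and $F\mapsto\av{O}:=\av{O(\eta(0))}$ are smooth for every observable $O$. The tensor $\CC=\nabla^2W_\beta(F)$ satisfies the strict Legendre--Hadamard condition.
\end{proposition}

For scalar nearest-neighbour models, see \cite{FS97} for the limits and \cite{AW22,AD22} for the existence of $\CC$. Let $G^{\rm C}$ be the fundamental solution of $-\divo\CC\nabla$. The CLE field of a force dipole $B\in\R^{N\times d}$ is
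\[
 u^B_i(x)=-\sum_{j,l}B_{jl}\,\partial_lG^{\rm C}_{ij}(x).
\]

\begin{theorem}\label{thm:cov}
Let $O_1,O_2$ be observables and $B_i=\partial_F\av{O_i}$. Then $x\mapsto\Cov\big(O_1(\eta(0)),O_2(\eta(x))\big)$ has a far-field expansion of type $(d,d)$, with leading term $\beta^{-1}B_2:\nabla u^{B_1}$.
\end{theorem}

\section{Far Field Expansion for Crystalline Defects}\label{sec:defects}
\subsection{Point defects}
A \emph{core energy} is a function $U\in C^\infty(E)$ that is bounded below and whose derivatives grow at most polynomially. It may be large and non-convex, and it may have several wells. We add $U(\eta(0))$ to the energy in \eqref{eq:gibbs} and write $\av{\cdot}_M^\df$ for the resulting expectation. With $w=e^{-\beta U(\eta(0))}$, the formation free energy is $\Fc(F)=-\beta^{-1}\log\av w$.

\begin{theorem}\label{thm:point}
Let $d\ge2$ and $\beta\in(0,\infty)$, let $V$ satisfy \eqref{eq:stab}, and let $U$ be a core energy. Then $\av{\Oc}^\df=\lim_M\av{\Oc}^\df_M$ exists for every local function $\Oc$, and $\Fc$ is smooth. With $P=-\nabla\Fc(F)$ the following statements hold.
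\begin{enumerate}
\item We have $\av{\eta(x)}^\df=\bar F+D\bar u(x)$, where $\bar u$ has a far-field expansion of type $(d-1,d)$ with leading term $u^P$.
\item For every observable $O$, the function $\av{O(\eta(x))}^\df-\av O$ has a far-field expansion of type $(d,d)$ with leading term $\partial_F\av O:\nabla u^P$.
\end{enumerate}
\end{theorem}

\subsection{Screw dislocations}
Now let $d=2$. Fix a Burgers vector $b\in\R^N$, a core position $\hat x$ lying on no bond $[x,x+\rho]$, and a half-line from $\hat x$ that avoids the lattice. We prescribe the slip across this half-line, as in eigenstrain models \cite{AO05}. Thus $\sigma_\rho(x)$ is $b$ times the signed number of counterclockwise crossings by the bond $[x,x+\rho]$, and the elastic strain is $\bar F+\sigma$ plus a discrete gradient.

The curl $c_{\rho'\rho}=D_{\rho'}\sigma_\rho-D_\rho\sigma_{\rho'}$ equals $b$ times the winding number about $\hat x$ of the parallelogram at $x$ spanned by $\rho'$ and $\rho$. It is finitely supported, with sum $b\det(\rho',\rho)$. Write $\hat f(k)=\sum_xf(x)e^{-ik\cdot x}$ and $|D(k)|^2=\sum_{\rho}|e^{ik\cdot\rho}-1|^2$, and define $\alpha:\Z^2\to E$ by
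\begin{equation}\label{eq:alpha}
 \hat\alpha_\rho(k)=|D(k)|^{-2}\sum_{\rho'\in\Rc}(e^{-ik\cdot\rho'}-1)\,\hat c_{\rho'\rho}(k).
\end{equation}
Then $D^*\alpha=0$. Moreover $\alpha$ has curl $c$ and tends to zero at infinity, so it differs from $\sigma$ by a discrete gradient.

In a periodic cell the Burgers vector must be compensated. We do this by a uniform background, setting
\[
 \alpha^{(M)}(x)=M^{-2}\sum_{k\ne0}\hat\alpha(k)e^{ik\cdot x},\qquad k\in\tfrac{2\pi}M\Z^2\big/2\pi\Z^2 .
\]
Let $\av{\cdot}_M^\df$ be the Gibbs state of the energy $\sum_{Q_M}V(\eta(x))+U(\eta(0))$ with $\eta=\bar F+\alpha^{(M)}+Du$. The CLE strain $\mathbf E$ of the dislocation is the unique $(-1)$-homogeneous field with
\begin{equation}\label{eq:CLE}
 \curl\mathbf E=b\,\delta_0,\qquad\divo\CC\mathbf E=0\qquad\text{in }\mathcal D'(\R^2).
\end{equation}

\begin{theorem}\label{thm:screw}
Let $d=2$ and $\beta\in(0,\infty)$, let $V$ satisfy \eqref{eq:stab}, and let $U$ be a core energy. Then $\av{\Oc}^\df=\lim_M\av{\Oc}_M^\df$ exists for every local function $\Oc$. For every observable $O$, the function $\av{O(\eta(x))}^\df-\av O$ has a far-field expansion of type $(1,1)$ with leading term $\partial_F\av O:\mathbf E$. In particular, the mean strain $\av{\eta_\rho(x)}^\df-F\rho$ has such an expansion, with leading term $\mathbf E(x)\rho$.
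\end{theorem}

\begin{remark}
The pattern of logarithms agrees with the zero-temperature theory of \cite{BHO22}. For a dislocation, the term of relative order $j$ carries at most $j$ logarithms. For a point defect, the first $d$ terms carry none.
\end{remark}

\begin{remark}
Place a second, point-like defect at $x$, with a core energy $U_2$ such that $w_2=e^{-\beta U_2}$ is an observable. The interaction free energy is $-\beta^{-1}\log\big(\av{w_2(\eta(x))}^\df/\av{w_2}\big)$, so it also has an expansion to all orders. Its leading term is $-P_2:\nabla u^P$ or $-P_2:\mathbf E$, where $P_2$ is the dipole tensor of the second defect. These are the classical interaction formulas.
\end{remark}

\section{Conclusions and Outlook}\label{sec:conclusions}
Thermal fluctuations change the coefficients of the far-field expansion but leave its form intact. To leading order, each local average equals its value in a homogeneous crystal held at the local CLE strain. Several questions remain open.
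\begin{itemize}
\item \emph{Large strains.} Condition \eqref{eq:stab} confines the bulk to one elastic well. It excludes melting, and it excludes invariance under large rotations. It enters the proof only through \S~\ref{sec:response}. Proving the estimates of that section at low temperature, perhaps by the methods of \cite{ABKM19}, would extend the theory to frame-indifferent potentials.
\item \emph{Mobile and edge dislocations.} Our dislocation is pinned, because its slip is prescribed. We treat neither thermally activated glide nor the lattice mismatch of an edge dislocation.
\item \emph{Computation.} The higher coefficients are given by integrals, over the scale $L$, of thermal response functions. We have not reduced them to a hierarchy of continuum equations with finitely many material constants, and we have not studied the limit $\beta\to\infty$.
\end{itemize}

\section{Proofs - Response Estimates}\label{sec:response}
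We treat both defects together. For a point defect let $\nu=0$ and $\alpha=0$. For a dislocation let $\nu=1$ and $d=2$. Constants in $\lesssim$ may depend on the model, on the observables and on fixed indices. They are locally uniform in $F$, and never depend on the scale $L$, the cell size $M$ or the time $t$. We write $|x|_0=(1+|x|^2)^{1/2}$ and $\T^d=\R^d/2\pi\Z^d$. For $k\in\T^d$, $|k|$ is the distance to $0$.

\subsection{The regularised model}
Let $D(k)$ be the symbol of $D$. Fix a smooth radial function $\chi:\R^d\to[0,1]$ with $\chi=0$ for $|k|\le\frac12$ and $\chi=1$ for $|k|\ge1$. For $L\ge1$ and $k\in[-\pi,\pi]^d$ define
\[
 S_L(k)=\chi(Lk)\frac{D(k)}{|D(k)|},\qquad C_L=S_LS_L^*,\qquad\hat\alpha_L(k)=\chi(Lk)\hat\alpha(k).
\]
We often drop the index $L$ on $S$ and $C$. We have $|\nabla^mS(k)|\lesssim(L^{-1}+|k|)^{-m}$ and $|\nabla^m\hat\alpha_L(k)|\lesssim(L^{-1}+|k|)^{-m-1}$. A dyadic decomposition and Mikhlin's multiplier theorem give, for the convolution kernels and for every $m$,
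\begin{equation}\label{eq:kernels}
 |S(x)|\lesssim|x|_0^{-d}|x/L|_0^{-m},\qquad|\alpha_L(x)|\lesssim|x|_0^{-1}|x/L|_0^{-m},\qquad\|S\|_{\ell^4\to\ell^4}+\|S^*\|_{\ell^4\to\ell^4}\lesssim1 .
\end{equation}
We always take $M\ge L$ and regard $M$-periodic fields as functions on $\Z^d$. In the periodic cell, $\alpha_L$ denotes the periodisation of $\alpha_L$, which obeys the same bound on $Q_M$.

Fix two observables $O=(O_1,O_2)$. For $(A,J)\in\mathbb A:=E\times\R^2$ let
\[
 \tilde V(A,J)=\beta V(\bar F+A)-\tfrac12|\bar F+A|^2+J\cdot O(\bar F+A).
\]
We regard $E$ as a subspace of $\mathbb A$. For periodic fields $a:\Z^d\to\mathbb A$ and $\phi:\Z^d\to\R^N$ put
\[
 \xi=a+S\phi,\qquad H(\phi)=\sum_{x\in Q_M}\Big(\tfrac12|\phi(x)|^2+\tilde V(\xi(x))\Big),\qquad\Vc(a)=-\log\int e^{-H}\,d\phi .
\]
Let $\av{\cdot}_a$ be the expectation for the density $e^{\Vc(a)-H}$. Let $\eta$ be $\bar F$ plus the $E$-component of $\xi$. Primes denote derivatives in $a$, and gradients are taken in $\ell^2(Q_M)$. Thus $\Vc'(a)$ is the field $\av{\nabla\tilde V(\xi(x))}_a$, and its $J$-component is $\av{O(\eta(x))}_a$.

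If $L=M$, then $\chi(Lk)=1$ at every non-zero wave vector of the cell. In that case $S\phi=Du$ with $u=|D|^{-1}\phi$, and the zero mode of $\phi$ decouples. Since $D^*(\bar F+\alpha_M)=0$ and $\alpha_M=\alpha^{(M)}$, the law of $\eta$ under $\av{\cdot}_{\alpha_M}$ is the Gibbs state of \S~\ref{sec:defects} with $U=0$.

Let $J$ be uniformly small. Then all derivatives of $\tilde V$ of order at least two are bounded. Also $S^*S\le I$, and $S\psi$ is a discrete gradient. So \eqref{eq:stab} gives a $\lambda\in(0,1)$ such that, for every field $\xi$,
\begin{equation}\label{eq:hess}
 \lambda\le I+S^*\nabla^2\tilde V(\xi)S\le\lambda^{-1}\qquad\text{on }\ell^2(\Z^d).
\end{equation}
Cutting off periodic test functions on large boxes gives the same bounds on $\ell^2(Q_M)$, where this operator is $\nabla^2H$. Consequently, Lipschitz functions of $\phi$ have uniform Gaussian tails about their means \cite{BGL14}.

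Completing the square gives $\log\av{e^{(h,\phi)}}_a=\frac12|h|^2+\Vc(a)-\Vc(a+Sh)$. Hence
\begin{equation}\label{eq:meancov}
 \av\phi_a=-S^*\Vc'(a),\qquad\Cov_a(\phi)=I-S^*\Vc''(a)S,\qquad\lambda\le\Cov_a(\phi)\le\lambda^{-1}.
\end{equation}
The upper bound is the Brascamp--Lieb inequality. The lower bound follows by Cauchy--Schwarz from $\Cov((\psi,\phi),(\psi,\nabla H))=|\psi|^2$ and $\av{(\psi,\nabla H)^2}=\av{\nabla^2H[\psi,\psi]}$. If $a$ is constant, then $\Vc'(a)$ is a constant field, and $S^*$ annihilates it.

\subsection{Contraction and response}
\begin{lemma}\label{lem:meyers}
There are $r\in(2,4)$ and $c_0>0$ with the following property. For $s>d$ let $\|f\|_s=\big\||x/L|_0^{-s}f\big\|_{\ell^r(\Z^d)}$. Then $S$ and $S^*$ are bounded in $\|\cdot\|_s$. There is an equivalent norm $\tn{\cdot}_s$ in which each of the operators
\[
 T=I-\lambda\big(I+S^*\nabla^2\tilde V(\xi)S\big)
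\]
has norm at most $1-c_0$. All constants are independent of $L$ and $\xi$.
\end{lemma}
\begin{proof}
By \eqref{eq:hess}, $T$ has norm at most $1-\lambda^2$ on $\ell^2$. By \eqref{eq:kernels} it is uniformly bounded on $\ell^4$. The Riesz--Thorin theorem gives $r>2$ and $c_0>0$ such that its norm on $\ell^r$ is at most $1-2c_0$.

Let $\omega(x)=|x/(RL)|_0^{-s}$ with $R\ge1$, and put $\tn f_s=\|\omega f\|_{\ell^r}$. Then
\[
 \Big|\frac{\omega(x)}{\omega(x-y)}-1\Big|\lesssim\frac{|y|}{RL}\,|y/L|_0^{s}.
\]
By \eqref{eq:kernels} and Young's inequality, $\omega S\omega^{-1}-S$ has norm $O(1/R)$ on $\ell^r$, and the same holds for $S^*$. Multiplication by $\nabla^2\tilde V(\xi)$ commutes with $\omega$. So $\omega T\omega^{-1}-T$ has norm at most $c_0$ if $R=R(s)$ is large enough.
\end{proof}

We set
\begin{equation}\label{eq:theta}
 \delta=d/r,\qquad\theta=d/2-\delta>0 .
\end{equation}
We will use three elementary facts. First, $\|f_1f_2\|_{s_1+s_2}\le\|f_1\|_{s_1}\|f_2\|_{s_2}$, because $\ell^r\subset\ell^\infty$. Second, $\||x|^m\|_s$ is comparable to $L^{\delta+m}$ if $s>d+m$. Third, $\|f\|_s\lesssim\|f\|_{\ell^r(Q_M)}$ for periodic $f$.

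\begin{proposition}\label{prop:response}
Let $a$ be a periodic field with $J=0$. Let $b_1,\dots,b_n$ be periodic $\mathbb A$-valued fields, where $n\ge1$, and let $s_i>d$ and $s=\sum s_i$. Then
\begin{equation}\label{eq:resp1}
 \big\|(\Vc')^{(n)}(a)[b_1,\dots,b_n]\big\|_s\lesssim\prod_i\|b_i\|_{s_i}.
\end{equation}
If $\|a\|_{\ell^r(Q_M)}\lesssim1$, then each $\eta(x)$ has Gaussian tails uniformly in $L$ and $M$, and every local function $\Oc$ satisfies
\begin{equation}\label{eq:resp2}
 \big|\partial_a^n\av{\Oc}_a[b_1,\dots,b_n]\big|\lesssim\prod_i\|b_i\|_{s_i}.
\end{equation}
\end{proposition}
\begin{proof}
With a periodic family $B$ of Brownian motions, solve
\begin{equation}\label{eq:sde}
 d\phi_t=-\lambda\nabla H(\phi_t)\,dt+\sqrt{2\lambda}\,dB_t,\qquad\phi_0=0 .
\end{equation}
For each noise path the solution is smooth in $a$. For a non-empty $I\subset\{1,\dots,n\}$, let $\phi_I$ and $\xi_I$ be the derivatives of $\phi_t$ and $\xi_t$ in the directions $(b_i)_{i\in I}$. Then
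\[
 \partial_t\phi_I=-\phi_I+T_t\phi_I-\lambda S^*f_I,\qquad\phi_I(0)=0,
\]
where $T_t$ is as in Lemma~\ref{lem:meyers}. If $I=\{i\}$, then $f_I=\nabla^2\tilde V(\xi_t)b_i$. Otherwise $f_I$ is the sum of $\nabla^{j+1}\tilde V(\xi_t)[\xi_{I_1},\dots,\xi_{I_j}]$ over the partitions of $I$ into $j\ge2$ blocks.

Put $s_I=\sum_{i\in I}s_i$. Duhamel's formula with the factor $e^{-t}$, together with Lemma~\ref{lem:meyers}, gives $\sup_t\|\phi_I\|_{s_I}\lesssim\sup_t\|f_I\|_{s_I}$. Induction on $|I|$ and the product inequality yield the deterministic bound
\[
 \sup_t\|\xi_I(t)\|_{s_I}\lesssim\prod_{i\in I}\|b_i\|_{s_i}.
\]
By the chain rule, \eqref{eq:resp1} holds with $\mathbb E\nabla\tilde V(\xi_t)$ in place of $\Vc'$. Likewise \eqref{eq:resp2} holds for $\mathbb E\Oc(\eta_t)$, with the additional factor $\sum_{1\le j\le n}\mathbb E|\nabla^j\Oc(\eta_t)|$.

Now fix $L$ and $M$. By \eqref{eq:hess}, the dynamics converges to the equilibrium $\av{\cdot}_a$ with all moments. The bounds just proved hold for every order $n$, and also for small $J$. So the derivatives in $a$ converge as well. This proves \eqref{eq:resp1}, and \eqref{eq:resp2} up to the additional factor.

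For linear $\Oc$ that factor is a constant. Since $\av{\eta(x)}_0=\bar F$, it follows that $\av{\eta(x)}_a$ is bounded for each fixed $x$. This gives the Gaussian tails, and these bound the factor for general $\Oc$.
\end{proof}

\subsection{The thermodynamic limit}
A dot denotes $\partial_L$. By Gaussian integration by parts, integrals of the form $\int f(a+S_L\phi)e^{-|\phi|^2/2}d\phi$ solve the heat equation $\dot h=\frac12\Tr[\dot Ch'']$ in the variable $a$. We apply this to $e^{-\Vc}$ and to $e^{-\Vc}\av{\Oc}_a$; uniform convexity of $H$ justifies the computation. The result is Polchinski's equation and its linearisation:
\begin{equation}\label{eq:polchinski}
 \dot\Vc=\tfrac12\Tr[\dot C\Vc'']-\tfrac12(\Vc',\dot C\Vc'),\qquad\Lc\av{\Oc}_a=0,
\end{equation}
where
\[
 \Lc f:=\dot f-\tfrac12\Tr[\dot Cf'']+(\Vc',\dot Cf').
\]

\begin{proposition}\label{prop:limit}
Let $\Oc$ be a local function, and let $a=0$ or $a=\alpha_L$. Then $\av{\Oc}_a$ converges as $M\to\infty$ with $L$ fixed. It also converges as $L\to\infty$ with $M\ge L$ arbitrary, to a limit that does not depend on the choice of $M$.
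\end{proposition}
\begin{proof}
\emph{Step 1: $a=0$ and $L$ fixed.} We couple two dynamics, in the manner of \cite{FS97}. Solve \eqref{eq:sde} with periods $M$ and $M'\ge M$, using noises that agree on $Q_M$. Both solutions satisfy
\[
 \phi_t=\zeta_t+\int_0^te^{-(t-t')}\mathcal N(\phi_{t'})\,dt',\qquad\zeta_t=\sqrt{2\lambda}\int_0^te^{-(t-t')}dB_{t'},
\]
with the same map $\mathcal N(\phi)=\phi-\lambda(\phi+S^*\nabla\tilde V(S\phi))$. By Lemma~\ref{lem:meyers}, $\mathcal N$ is a contraction in $\tn{\cdot}_s$. The two processes $\zeta$ agree on $Q_M$ and have bounded moments. Hence
\[
 \sup_t\mathbb E\big\|S(\phi^M_t-\phi_t^{M'})\big\|_s\lesssim\big\|\mathbf 1_{\Z^d\setminus Q_M}\big\|_s\longrightarrow0\qquad(M\to\infty).
\]
Letting $t\to\infty$ shows that the finite-dimensional laws of $\eta$ converge. By the Gaussian tails, so do the expectations of continuous functions of at most exponential growth.

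\emph{Step 2: $a=0$ and $L\to\infty$.} At $a=0$ we have $\dot C\Vc'=0$. The symbol $L\dot C$ is bounded and is supported on $O((M/L)^d)$ wave vectors of the cell. A plane wave has norm $O(L^\delta)$. So \eqref{eq:polchinski} and \eqref{eq:resp2} give
\[
 |L\partial_L\av{\Oc}_0|\lesssim L^{-d+2\delta}=L^{-2\theta}\qquad\text{for }L\le M.
\]
Together with Step 1 this proves convergence, again also for continuous functions of exponential growth.

\emph{Step 3: $a=\alpha_L$.} The periodised $\alpha_L$ converges pointwise, to $\alpha_L$ in the first limit and to $\alpha$ in the second. On $Q_M$ it is dominated by $|x|_0^{-1}$, which lies in $\ell^r(\Z^2)$ because $r>2$. By \eqref{eq:resp2}, $\av{\Oc}_a$ is uniformly Lipschitz in $a\in\ell^r(Q_M)$ on bounded sets. We may therefore replace $a$ by a fixed, finitely supported field, with an arbitrarily small error. For such a field, $\av{\Oc}_a$ is a quotient of two expectations $\av{\cdot}_0$ of continuous functions of finitely many $\eta(x)$ with at most exponential growth. Steps 1 and 2 apply to these.
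\end{proof}

The core energy is included by the formula $\av{\Oc w}_{\alpha_L}/\av w_{\alpha_L}$, and $\av w_{\alpha_L}\gtrsim1$ by Jensen's inequality. Taking $L=M$ proves the existence of all limits of expectations asserted in \S\S~\ref{sec:general} and~\ref{sec:defects}. The same limits are obtained by letting first $M\to\infty$ and then $L\to\infty$.

\subsection{Response functions}
The free energy of the defect in the imposed field $a$ is
\[
 Y(a)=\Vc^\df(a)-\Vc(a),\qquad\text{where}\quad\Vc^\df(a)=\Vc(a+\alpha_L)-\log\av w_{a+\alpha_L}.
\]
We will use the mean of $\xi$ as the independent variable. By \eqref{eq:meancov} this mean is $\Xi(a)=a-C\Vc'(a)$. We have $\Xi(0)=0$, and $\Xi'(0)$ has the inverse
\begin{equation}\label{eq:inverse}
 (I-C\Vc'')^{-1}=I+S\Cov(\phi)^{-1}S^*\Vc''.
\end{equation}
So $\Xi$ has a smooth inverse $\Theta$ near $0$. Define
\[
 \Tc=\Vc'\circ\Theta,\qquad\Yc=Y\circ\Theta,\qquad\Lambda=\Xi'\circ\Theta=(I+C\Tc')^{-1}.
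\]
The last identity holds because $\Theta(a)=a+C\Tc(a)$.

For $k=(k_1,\dots,k_n)$ and $I\subset[n]=\{1,\dots,n\}$, write $k^I=(k_i)_{i\in I}$, $k_I=\sum_{i\in I}k_i$ and $K=k_{[n]}$. Let $e_q(x)=e^{iq\cdot x}$. For $n\ge1$ and wave vectors of the cell, we define the symbols $\gamma_n$ and $y_n$ by
\begin{align*}
 \Tc^{(n)}(0)[e_{k_1}a_1,\dots,e_{k_n}a_n]&=e_K\,\gamma_n(k)[a_1,\dots,a_n],\\
 \Yc^{(n)}(0)[e_{k_1}a_1,\dots,e_{k_n}a_n]&=y_n(k)[a_1,\dots,a_n].
\end{align*}
The first definition uses the translation invariance of $\Tc$. The symbol of $\Lambda(0)$ is $\Lambda_\emptyset=(I+C\gamma_1)^{-1}$.

\begin{lemma}\label{lem:apriori}
For fixed $L$, the symbols converge uniformly as $M\to\infty$ to smooth functions on $(\T^d)^n$. They are bounded uniformly in $M$, locally uniformly in $L$. The limits satisfy
\begin{equation}\label{eq:apriori}
 |\nabla^m\gamma_n|\lesssim L^{(n-1)\delta+m},\qquad|\nabla^my_n|\lesssim L^{\nu+(n-\nu)\delta+m},\qquad|\Lambda_\emptyset|\lesssim1,
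\end{equation}
and $I+S^*\gamma_1S\ge\lambda$.
\end{lemma}
\begin{proof}
We first estimate $Y$. Write $\Vc(a+\alpha_L)-\Vc(a)=\int_0^1(\Vc'(a+t\alpha_L),\alpha_L)\,dt$. By \eqref{eq:kernels} we have $\||x/L|_0^s\alpha_L\|_{\ell^{r'}(Q_M)}\lesssim L^{1-\delta}$, where $r'<2$ is the conjugate exponent. H\"older's inequality and Proposition~\ref{prop:response} give
\begin{equation}\label{eq:resp3}
 |Y^{(n)}(0)[b_1,\dots,b_n]|\lesssim L^{\nu(1-\delta)}\prod_i\|b_i\|_{s_i}.
\end{equation}

Let $b_i$ be the periodic unit mass at $x_i\in Q_M$, so that $\|b_i\|_s\lesssim|x_i/L|_0^{-s}$. By \eqref{eq:resp1} and \eqref{eq:resp3}, the kernels of $(\Vc')^{(n)}(0)$ at the output site $0$ and of $Y^{(n)}(0)$ decay faster than any power of $\max_i|x_i|/L$, uniformly in $M$. Their entries are polynomials in expectations of local functions and in $1/\av w$. So they converge as $M\to\infty$, by Proposition~\ref{prop:limit}. Hence their symbols, which we call $v_n$ and $Y_n$, converge uniformly to smooth functions. The bounds \eqref{eq:resp1} and \eqref{eq:resp3} pass to the limit for finitely supported $b_i$, and by density for all $b_i$ of finite norm.

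Now take $b_i$ to be derivatives of $e_{k_i}$ with respect to $k_i$, and take the $s_i$ large. This gives
\[
 |\nabla^mY_n|\lesssim L^{\nu(1-\delta)+n\delta+m},\qquad\big\|\nabla_k^m\big(e_Kv_n(k)\big)\big\|_s\lesssim L^{n\delta+m}.
\]
Since $\||x|^j\|_s$ is comparable to $L^{\delta+j}$, the Leibniz rule and induction on $m$ turn the second bound into $|\nabla^mv_n|\lesssim L^{(n-1)\delta+m}$.

In particular $\Lambda_\emptyset=I-Cv_1$ is bounded. By \eqref{eq:inverse} and \eqref{eq:meancov} so is its inverse, and the $m$-th derivatives of the inverse are $O(L^m)$. Differentiating $\Theta=a+C\Vc'(\Theta)$ gives, for $n\ge2$,
\[
 \Theta^{(n)}(0)=\Lambda(0)^{-1}C\sum(\Vc')^{(j)}(0)\big[\Theta^{(n_1)}(0),\dots,\Theta^{(n_j)}(0)\big].
\]
The sum is over the partitions of $[n]$ into $j\ge2$ blocks of sizes $n_i$. Because $(j-1)+\sum(n_i-1)=n-1$, induction shows that the symbol of $\Theta^{(n)}(0)$ converges as $M\to\infty$ and has $m$-th derivatives of size $L^{(n-1)\delta+m}$. The chain rule for $\Tc$ and $\Yc$ then gives \eqref{eq:apriori}. Finally, $\gamma_1=v_1(I-Cv_1)^{-1}$, so $I+S^*\gamma_1S=(I-S^*v_1S)^{-1}\ge\lambda$ by \eqref{eq:meancov}.
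\end{proof}

\section{The Flow Equations and Series Expansion}\label{sec:flow}
\subsection{The flow equations}
\begin{lemma}\label{lem:flow}
In the periodic cell, near $a=0$, let $Q=\frac12\Lambda\dot C\Lambda^T$. Then, with the first equation read componentwise,
\[
 \dot\Tc=\Tr[Q\Tc''],\qquad\dot\Yc=\Tr[Q\Yc'']-(\Yc',Q\Yc')+(\Yc',\Lambda\dot\alpha_L)+(\Tc,\dot\alpha_L).
\]
\end{lemma}
\begin{proof}
Differentiating \eqref{eq:polchinski} in $a$ gives $\Lc\Vc'=0$. Hence $\Lc\Xi=\dot C\Vc'-\dot C\Vc'=0$. By the chain rule, every function $f$ of $(L,a)$ therefore satisfies
\[
 \Lc(f\circ\Xi)=\big(\dot f-\Tr[Qf'']\big)\circ\Xi .
\]
The choice $f=\Tc$ gives the first equation.

The function $\Vc^\df$ solves the first equation of \eqref{eq:polchinski} with the additional term $((\Vc^\df)',\dot\alpha_L)$ on the right. Subtracting the equation for $\Vc$ gives
\[
 \Lc Y=-\tfrac12(Y',\dot CY')+(\Vc'+Y',\dot\alpha_L).
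\]
Now take $f=\Yc$ and use $Y'\circ\Theta=\Lambda^T\Yc'$.
\end{proof}

We differentiate these equations at $a=0$ in the directions $e_{k_1},\dots,e_{k_n}$. The derivative of $\Lambda$ in the directions indexed by $I$ maps $e_q$ to $e_{q+k_I}\Lambda_I(q)$. For $I\neq\emptyset$,
\begin{equation}\label{eq:LambdaI}
 \Lambda_I(q)=-(\Lambda_\emptyset C)(q+k_I)\sum_{\emptyset\ne I'\subset I}\gamma_{|I'|+1}\big(k^{I'},q+k_{I\setminus I'}\big)\Lambda_{I\setminus I'}(q).
\end{equation}
For $f=\gamma$ or $f=y$, and for disjoint sets $I_j$, put
\begin{align*}
 f_{I_0I_1}(q)&=f_{|I_0|+1}\big(k^{I_0},q+k_{I_1}\big)\Lambda_{I_1}(q),\\
 f_{I_0I_1I_2}(q)&=f_{|I_0|+2}\big(k^{I_0},q+k_{I_1},-q+k_{I_2}\big)\big(\Lambda_{I_1}(q)\otimes\Lambda_{I_2}(-q)\big).
\end{align*}
The matrices $\Lambda$ act on the last one or two arguments. Let $c_L=\frac12L\partial_LC_L$ and $\omega_L=L\partial_L\hat\alpha_L$. Both are supported in the shell $\frac1{2L}\le|q|\le\frac1L$, and $|c_L|\lesssim1$, $|\omega_L|\lesssim L$. With $dq$ denoting the normalised measure on $\T^d$, we obtain
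\begin{align}
 L\partial_L\gamma_n&=\sum\int\gamma_{I_0I_1I_2}(q):c_L(q)\,dq,\label{eq:flowg}\\
 L\partial_Ly_n&=\sum\int y_{I_0I_1I_2}(q):c_L(q)\,dq-\sum\int y_{I_0I_1}(q)\otimes y_{I_2I_3}(-q):c_L(q)\,dq\nonumber\\
 &\quad+\sum\int y_{I_0I_1}(q)\cdot\omega_L(q)\,dq+\gamma_n(k)\cdot\omega_L(-K).\label{eq:flowy}
\end{align}
The sums run over the ordered partitions of $[n]$ into possibly empty sets. In the periodic cell the integrals are Riemann sums. By Lemma~\ref{lem:apriori} and dominated convergence, the equations hold, integrated in $L$, for the limits as $M\to\infty$. From now on we work only with these limits. We call the last term of \eqref{eq:flowy} the \emph{source}.

\subsection{Uniform bounds}
For a direction $z\in(\R^d)^n\setminus\{0\}$, let $\partial_z$ be the derivative in $k$ along $z$, and let $z_I=\sum_{i\in I}z_i$. Define the weights
\begin{equation}\label{eq:weights}
 \varrho_L(k,z)=\Big(L^{-1}+\min_{I:\,z_I\ne0}|k_I|\Big)^{-1},\qquad\mu_L(k)=\big(L^{-1}+|K|\big)^{-\nu}.
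\end{equation}
Both are non-decreasing in $L$, and $1\lesssim\varrho_L\le L$, $1\lesssim\mu_L\le L^\nu$. Put $g=d-\nu$.

\begin{proposition}\label{prop:sharp}
For all $n\ge1$, $m\ge0$ and $z$,
\begin{equation}\label{eq:sharp}
 |\partial_z^m\gamma_n|\lesssim\varrho_L^m,\qquad|\partial_z^my_n|\lesssim\mu_L\varrho_L^m .
\end{equation}
The $m$-th derivatives of the integrals in \eqref{eq:flowg} and \eqref{eq:flowy} are $O(L^{-d}\varrho_L^m)$ and $O(L^{-g}\mu_L\varrho_L^m)$, respectively.
\end{proposition}
\begin{proof}
We begin with three observations. Insert \eqref{eq:LambdaI} into the integrands. Each factor that depends on $k$ is then evaluated at a list of wave vectors whose partial sums are of the form $k_I$ or $k_I\pm q$. When $k$ moves along $z$, such a sum moves along $z_I$. As $|q|\le1/L$, the weight $\varrho_L$ of the list, for the induced direction, is at most $2\varrho_L(k,z)$. Next, the shell has volume $O(L^{-d})$. Finally, for $x_1,x_2,\tau\ge0$, $e\in\R$ and $h>0$,
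\begin{equation}\label{eq:elem}
 (x_1-\tau)_++(x_2-\tau)_+\le(x_1+x_2-\tau)_+,\qquad\int_1^Ll^{-h+(e+h-\theta)_+}\frac{dl}l\lesssim L^{(e-\theta/2)_+}.
\end{equation}

\emph{Step 1: the bulk.} Suppose that, for some $\tau\ge0$ and all $n,m,z$,
\begin{equation}\label{eq:hypg}
 |\partial_z^m\gamma_n|\lesssim\varrho_L^mL^{e_+},\qquad e=(n-1)\delta+m-\tau .
\end{equation}
For $\tau=0$ this follows from \eqref{eq:apriori}. The symbol $C$ satisfies $|\partial_z^mC|\lesssim\varrho_L^m$. Since $\Lambda_\emptyset$ is bounded, the rule for differentiating an inverse shows that it satisfies \eqref{eq:hypg} with $n=1$.

Each integrand in \eqref{eq:flowg} is a product of $c_L$, of factors $C$ and $\Lambda_\emptyset$, and of factors $\gamma_{n_j}$ with $\sum_j(n_j-1)=n+1$. By the Leibniz rule and \eqref{eq:elem},
\[
 |\partial_z^mL\partial_L\gamma_n|\lesssim\varrho_L^m\,L^{-d+(e+2\delta)_+},\qquad\text{and}\qquad2\delta\le d-\theta .
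\]
We integrate from $L=1$, where \eqref{eq:apriori} bounds the initial value. By \eqref{eq:elem} and the monotonicity of $\varrho_L$, we obtain \eqref{eq:hypg} with $\tau+\theta/2$ in place of $\tau$. So \eqref{eq:hypg} holds for arbitrarily large $\tau$, which proves the first bound in \eqref{eq:sharp}. It follows that $|\partial_z^m\Lambda_I(q)|\lesssim\varrho_L^m$ for $q$ in the shell.

\emph{Step 2: the defect.} The source vanishes unless $\frac1{2L}\le|K|\le\frac1L$. A derivative of $\omega_L(-K)$ is non-zero only if $z_{[n]}\ne0$, and then it costs a factor $L\lesssim\varrho_L$. So the $m$-th derivative of the source is $O(\mu_L\varrho_L^m)$. For fixed $k$ the source is supported in an interval of $\log L$ of length at most $\log2$. Its integral against $dL/L$ therefore obeys the same bound.

Suppose now that, for some $\tau\ge0$ and all $n,m,z$,
\[
 |\partial_z^my_n|\lesssim L^\nu\varrho_L^mL^{e_+},\qquad e=(n-\nu)\delta+m-\tau .
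\]
Again this holds for $\tau=0$. The first integral in \eqref{eq:flowy} contains $y_{n'}$ with $n'\le n+2$. The second contains $y_{n'}y_{n''}$ with $n'+n''\le n+2$. The third is present only for $\nu=1$, and contains $y_{n'}$ with $n'\le n+1$. Their $m$-th derivatives are bounded by $L^\nu\varrho_L^m$ times
\[
 L^{-d+(e+2\delta)_+},\qquad L^{-g+(e+(2-\nu)\delta)_+},\qquad L^{-1+(e+\delta)_+},
\]
respectively. By \eqref{eq:theta}, each of these is at most $L^{-g+(e+g-\theta)_+}$. As in Step 1, integration raises $\tau$ by $\theta/2$. We conclude that $|\partial_z^my_n|\lesssim L^\nu\varrho_L^m$. This proves \eqref{eq:sharp} if $\nu=0$.

\emph{Step 3: the weight for $\nu=1$.} By Step 2, the $m$-th derivatives of all three integrals are $O(\varrho_L^m)$. Hence $|\partial_z^my_n|\lesssim(\mu_L+\log L)\varrho_L^m$. We insert this bound once more. The total wave vector of $y$ is $K$ in the first integral and $K+q$ in the third. In the second integral the two totals add up to $K$. So one of the two weights is $O(\mu_L(k))$, and the other is at most $L$. All three integrals are thus $O(L^{-1}(\mu_L+\log L)\varrho_L^m)$, and integration gives \eqref{eq:sharp}.

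Inserting \eqref{eq:sharp} into the integrals in the same way proves the last assertion.
\end{proof}

\subsection{The expansion at small wave vectors}
Let $\Xc$ be a space with a family of seminorms, and let $g\ge1$ and $p\ge0$ be integers. A family $f(\eps)$ belongs to $\Pc_p^g(\Xc)$ if there are $f_{j,q}\in\Xc$ such that, in each seminorm,
\begin{equation}\label{eq:Pp}
 f(\eps)=\sum_{j<p}\ \sum_{0\le q\le j/g}\eps^j\log^q\eps\;f_{j,q}+O(\eps^{p-1/2})\qquad\text{as }\eps\to0 .
\end{equation}
The coefficients are unique. Bounded families belong to $\Pc^g_0$, and $\eps^g\Pc_p^g\subset\Pc_{p+g}^g$. For $p\ge1$, continuous multilinear maps preserve $\Pc_p^g$. The space $C^\infty$ carries the seminorms of locally uniform convergence of all derivatives.

The next lemma is a version of the singular asymptotics lemma of Br\"uning and Seeley \cite{BS85}.

\begin{lemma}\label{lem:sal}
Let $\Phi(t,\kappa)=\Sigma(t,\kappa)+t^g\Psi(t,\kappa)$ for $0<t\le1$, with $\Sigma\in\Pc^g_{p+g}(C^\infty)$ and $\Psi\in\Pc^g_p(C^\infty)$. Assume that both are bounded in $C^\infty$ for $t$ away from $0$, and that $\Sigma$ vanishes near $\kappa=0$. Then, for $\nu\in\{0,1\}$,
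\[
 \int_\eps^1(\eps/t)^\nu\,\Phi(t,\eps\kappa/t)\,\frac{dt}t\ \in\ \Pc_{p+g}^g(C^\infty).
\]
\end{lemma}
\begin{proof}
Let $p'=p+g$. Taylor expansion at $\kappa=0$ gives $\Phi=\sum_{i<p'}t^g\Psi_i(t)[\kappa]^i+\tilde\Phi$. Here $\Psi_i\in\Pc_p^g$ and $\tilde\Phi\in\Pc_{p'}^g(C^\infty)$. The coefficients and the remainder of $\tilde\Phi$ vanish to order $p'$ at $\kappa=0$.

The $i$-th Taylor term contributes
\[
 \eps^{\nu+i}\int_\eps^1t^{g-\nu-i-1}\Psi_i(t)[\kappa]^i\,dt .
\]
A term $t^j\log^qt$ of $\Psi_i$ produces a multiple of $\eps^{\nu+i}$, and $\eps^{j+g}$ times a polynomial in $\log\eps$ of degree at most $q+1\le(j+g)/g$. For the remainder of $\Psi_i$ the integrand is $O(t^{e-1})$, where $e=p'-\nu-i-\frac12\ne0$. If $e>0$, its integral is a constant plus $O(\eps^e)$. If $e<0$, it is $O(\eps^e)$. All these contributions have the required form.

For $\tilde\Phi$ we substitute $t=\eps/s$ and obtain $\int_\eps^1s^\nu\tilde\Phi(\eps/s,s\kappa)\,ds/s$. Each coefficient satisfies $\tilde\Phi_{j,q}(s\kappa)=O(s^{p'})$ in $C^\infty$, and $j<p'$. So the integral of $s^\nu(\eps/s)^j\log^q(\eps/s)\tilde\Phi_{j,q}(s\kappa)$ extends to $s=0$ with an error $O(\eps^{p'})$. The extended integral is $\eps^j$ times a polynomial of degree at most $q$ in $\log\eps$. The remainder contributes at most a constant times $\int_\eps^1(\eps/s)^{p'-1/2}s^{p'}ds/s\lesssim\eps^{p'-1/2}$.
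\end{proof}

We now rescale, with $L=\ell/\eps$ and $k=\eps\kappa$:
\[
 \tilde\gamma_n(\eps;\ell,\kappa)=\gamma_{n,\ell/\eps}(\eps\kappa),\qquad\tilde y_n(\eps;\ell,\kappa)=\eps^\nu y_{n,\ell/\eps}(\eps\kappa).
\]
Let $\Xc_n^\nu$ be the space of continuous functions of $\ell\ge1$ and $\kappa\in(\R^d)^n$, smooth in $\kappa$, for which all the seminorms
\[
 \sup_{\ell\ge1,\ |\kappa|\le R}\ \mu_\ell(\kappa)^{-1}\varrho_\ell(\kappa,z)^{-m}\,|\partial_z^mf(\ell,\kappa)|
\]
are finite. The weights are those of \eqref{eq:weights}, formed with the Euclidean norm. Proposition~\ref{prop:sharp} says that each seminorm of $\tilde\gamma_n$ in $\Xc_n^0$, and of $\tilde y_n$ in $\Xc_n^\nu$, stays bounded as $\eps\to0$. By polarisation, restriction to $\ell=1$ maps $\Xc_n^\nu$ continuously into $C^\infty$. Conversely, $C^\infty$ embeds into $\Xc_n^\nu$ as the functions independent of $\ell$.

\begin{proposition}\label{prop:series}
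For all $n\ge1$ and all $p$, we have $\tilde\gamma_n\in\Pc_p^d(\Xc_n^0)$ and $\tilde y_n\in\Pc_p^g(\Xc_n^\nu)$. The rescaled symbol $\Lambda_\emptyset$ belongs to $\Pc_p^d(\Xc_1^0)$.
\end{proposition}
\begin{proof}
\emph{The explicit factors.} Near $k=0$, the functions $D(k)/|D(k)|$ and $|k|\hat\alpha(k)$ are smooth functions of $(|k|,k/|k|)$. Therefore $C_{\ell/\eps}(\eps\kappa)$ has a power series expansion in $\eps$, to all orders, in $\Xc_1^0$. The same is true of $\eps\omega_{\ell/\eps}(\eps\kappa)$ in $\Xc^1_1$. It is also true of $c_{\ell/\eps}(\eps q'/\ell)$ and $(\eps/\ell)\omega_{\ell/\eps}(\eps q'/\ell)$, uniformly in $\ell\ge1$ and $\frac12\le|q'|\le1$.

\emph{The inverse.} Suppose that $\tilde\gamma_1\in\Pc_p^d$ with $p\ge1$. Then the rescaled symbol $I+C\gamma_1$ lies in $\Pc_p^d$ and has the form $f_0+h$, with $f_0$ independent of $\eps$ and $h=O(\eps^{1/2})$. Its inverse is bounded by \eqref{eq:apriori}. So $f_0^{-1}$ is bounded and lies in $\Xc_1^0$. The Neumann series with $2p$ terms now shows that the rescaled $\Lambda_\emptyset$ lies in $\Pc_p^d$.

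\emph{The rescaled equations.} We treat $f_n=\tilde\gamma_n$ first, with $\nu=0$ and $g=d$, and then $f_n=\tilde y_n$. Substituting $q=\eps q'/\ell$ turns \eqref{eq:flowg} and \eqref{eq:flowy} into
\begin{equation}\label{eq:rescaled}
 \ell\partial_\ell f_n=\Sigma_n+\eps^g\ell^{-g}\Psi_n .
\end{equation}
Here $\Sigma_n=0$ for $\tilde\gamma_n$, and $\Sigma_n=\tilde\gamma_n\cdot\eps\omega_{\ell/\eps}(-\eps\kappa_{[n]})$ for $\tilde y_n$. Once $\tilde\gamma$ has been treated, $\Sigma_n$ lies in $\Pc^g_p(\Xc_n^\nu)$ for every $p$. It is supported where $\frac12\le\ell|\kappa_{[n]}|\le1$.

The term $\Psi_n$ is a finite sum of integrals over $\frac12\le|q'|\le1$. The integrands are products of the explicit factors, of $\Lambda_\emptyset$, and of the functions $\tilde\gamma_{n'}$ and $\tilde y_{n'}$, evaluated at wave vectors $\kappa_I$ and $\kappa_I\pm q'/\ell$. For $\nu=1$, the first integral of \eqref{eq:flowy} carries an additional factor $\eps/\ell$, and the second an additional factor $\ell^{-1}$. By the observations on $\varrho$ and $\mu$ in the proof of Proposition~\ref{prop:sharp}, these substitutions, products and integrals are continuous multilinear maps into $\Xc_n^\nu$. Hence $\Psi_n$ is bounded. Moreover, if $p\ge1$ and all $f_{n'}$ lie in $\Pc_p^g$, then $\Psi_n\in\Pc_p^g$.

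\emph{Induction.} It remains to show that $\Psi_n\in\Pc_p^g$ implies $f_n\in\Pc_{p+g}^g$. Starting from $p=0$, this proves the proposition for all $n$ simultaneously.

Let $f_n^0$ be the unscaled symbol at $L=1$, which is smooth. Integrating the flow from $L=1$ to $L=1/\eps$, with $t=1/L$, gives
\[
 f_n(\eps;1,\kappa)=\eps^\nu f^0_n(\eps\kappa)+\int_\eps^1(\eps/t)^\nu\,(\Sigma_n+t^g\Psi_n)(t;1,\eps\kappa/t)\,\frac{dt}t .
\]
By Taylor's theorem and Lemma~\ref{lem:sal}, this lies in $\Pc_{p+g}^g(C^\infty)$. For $\ell>1$ we integrate \eqref{eq:rescaled}:
\[
 f_n(\eps;\ell,\kappa)=f_n(\eps;1,\kappa)+\int_1^\ell\Sigma_n\,\frac{d\ell'}{\ell'}+\eps^g\int_1^\ell(\ell')^{-g}\,\Psi_n\,\frac{d\ell'}{\ell'} .
\]
The weights are non-decreasing in $\ell$. So the second integral is a continuous operator on $\Xc_n^\nu$. The first is continuous on the functions with the support of $\Sigma_n$. This completes the induction.
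\end{proof}

\section{Proofs - Far Field Expansions for Crystalline Defects}\label{sec:proofs}
We first pass from symbols to the lattice.

\begin{lemma}\label{lem:fourier}
Let $\hat f\in C^\infty(\T^d\setminus\{0\})$ and $\tau<d$. Suppose that $\eps^\tau\hat f(\eps\,\cdot)\in\Pc_p^g(C^\infty(\R^d\setminus\{0\}))$ for all $p$. Then $f$ has a far-field expansion of type $(d-\tau,g)$. Its leading term is the inverse Fourier transform of the coefficient $f_{0,0}$, restricted to $x\ne0$.
\end{lemma}
\begin{proof}
Compare the expansions at $(\eps,t\kappa)$ and at $(\eps t,\kappa)$. By uniqueness, the terms of order $j$ in \eqref{eq:Pp} add up to $\eps^\tau h_j(\eps\kappa)$, where
\[
 h_j(k)=|k|^{j-\tau}\sum_{q\le j/g}\log^q|k|\;f_{j,q}(k/|k|).
\]
Let $\zeta$ be a smooth cut-off equal to one near $0$ and supported in the unit ball. The $l$-th derivatives of $\hat f-\zeta\sum_{j\le p}h_j$ are $O(|k|^{p+1/2-\tau-l})$. Each finite difference contributes a factor $e^{ik\cdot\rho}-1$. By a dyadic decomposition, the $m$-th differences of the inverse transform of this function are $O(|x|^{\tau-d-p-1/2-m})$.

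Each $h_j$ is locally integrable and is annihilated by $(k\cdot\nabla+\tau-j)^{\lfloor j/g\rfloor+1}$ in the sense of distributions. Its inverse transform on $\R^d$ is therefore annihilated by $(x\cdot\nabla+d+j-\tau)^{\lfloor j/g\rfloor+1}$. For $x\ne0$ this transform is smooth, and it differs from that of $\zeta h_j$ by a rapidly decreasing function. So it has the form of the $j$-th term in Definition~\ref{def:exp}. The term $j=p$ has the size allowed for $r_p$.
\end{proof}

\subsection{Removing the regularisation}
By Proposition~\ref{prop:sharp}, the right-hand sides of the flow equations are integrable against $dL/L$. So $\gamma_1(k)$ and $y_1(-k)$ converge as $L\to\infty$, for $k\ne0$. We call the limits $\gamma(k)$ and $\hat y(k)$. They are smooth on $\T^d\setminus\{0\}$, and the convergence is dominated by $1$ and by $|k|^{-\nu}$, respectively.

The same proposition gives $|L\partial_L\nabla\gamma_1|\lesssim L^{1-d}$. Hence $\gamma_1$ also converges at $k=0$, and
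\begin{equation}\label{eq:lip}
 |\gamma_{1,L}(k)-\gamma(0)|\lesssim|k|+L^{-d}.
\end{equation}
For $\nu=0$ the same argument gives $\hat y(k)=\hat y(0)+O(|k|)$. For $\nu=1$, the three integrals in \eqref{eq:flowy} are $O(\min\{1,(L|k|)^{-1}\})$. We integrate the source using \eqref{eq:lip} and the symmetry of $\Tc'(0)=\Vc''(I-C\Vc'')^{-1}$, and find
\begin{equation}\label{eq:ylead}
 \hat y(k)=\gamma(k)\hat\alpha(k)+O\big(|\log|k||\big)\qquad\text{as }k\to0 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:bulk}]
The limits of expectations exist by Proposition~\ref{prop:limit}. The derivative of $-(\beta M^d)^{-1}\log Z_M$ in a direction $G\in\R^{N\times d}$ is $\av{\nabla V(\eta(0))}_M\cdot\bar G$. It is locally bounded in $F$ and converges. So $W_\beta$ exists and is obtained by integrating $\av{\nabla V(\eta(0))}\cdot\bar G$.

On constant fields $\Theta$ is the identity, and adding $\bar G$ to $a$ replaces $F$ by $F+G$. Hence $\gamma_n(0)[\bar G]^n$ is the $n$-th derivative of $F\mapsto\av{\nabla\tilde V}_0$ in the direction $G$. For $\nu=0$, $y_n(0)[\bar G]^n$ is that of $-\log\av w_0$. These derivatives are bounded uniformly in $M$ for fixed $L$, by Lemma~\ref{lem:apriori}. In the limit $M\to\infty$ they are bounded uniformly in $L$, by Proposition~\ref{prop:sharp}. All bounds are locally uniform in $F$. Therefore $W_\beta$, $\av O$ and $\Fc$ are smooth, and the derivatives converge.

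Since $\nabla\tilde V=(\beta\nabla V(\eta)-\eta,\,O(\eta))$ and $\av\eta=\bar F$, we obtain
\begin{equation}\label{eq:constants}
\begin{gathered}
 \bar G'\cdot(I+\gamma(0))\bar G=\beta\,\CC[G',G],\qquad(\gamma(0)\bar G)_J=\partial_F\av O:G,\\
 \hat y(0)\cdot\bar G=-\beta P:G\quad\text{if }\nu=0 .
\end{gathered}
\end{equation}
Finally, in the inequality $I+S^*\gamma_1S\ge\lambda$ let $L\to\infty$, and then let the wave vector tend to $0$ along the ray through $k$. This gives $\beta\,\CC[v\otimes k,v\otimes k]\ge\lambda|v|^2\sum_\rho(k\cdot\rho)^2$ for all $v\in\R^N$.
\end{proof}

\subsection{The expansions and their leading terms}
\begin{proof}[Proof of Theorems~\ref{thm:point} and~\ref{thm:screw}]
The existence of the limits and the smoothness of $\Fc$ have already been shown.

\emph{Existence of the expansions.} The $J$-component of the field $Y'(0)$ is the mean of $O(\eta(x))$ in the regularised state with the defect, minus its mean in the regularised state without it. By the chain rule, $Y'(0)=\Lambda(0)^T\Yc'(0)$. So the Fourier transform of $Y'(0)$ is $y_1(-k)\Lambda_\emptyset(-k)$.

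As $L\to\infty$ this converges, dominated by the integrable function $|k|^{-\nu}$, to a function $\hat Y\in C^\infty(\T^d\setminus\{0\})$. By Proposition~\ref{prop:limit}, the $J$-component of $\hat Y$ is the Fourier transform of $\av{O(\eta(x))}^\df-\av O$.

By Proposition~\ref{prop:series}, the rescaled product $\eps^\nu y_1\Lambda_\emptyset$ lies in $\Pc_p^g(\Xc_1^\nu)$ for all $p$. On compact sets of $\kappa\ne0$, the seminorms of $\Xc_1^\nu$ control all derivatives, uniformly in $\ell$. Choose a sequence $\ell\to\infty$ along which all coefficients converge in $C^\infty(\R^d\setminus\{0\})$. In the limit we obtain
\[
 \eps^\nu\hat Y(\eps\,\cdot)\in\Pc_p^g\big(C^\infty(\R^d\setminus\{0\})\big)\qquad\text{for all }p.
\]
Lemma~\ref{lem:fourier} now gives an expansion of type $(d-\nu,d-\nu)$, as claimed in both theorems.

The first identity of \eqref{eq:meancov} also holds for $\Vc^\df$. Hence the mean strain $\mathsf e=\av\eta^\df-\bar F$ satisfies
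\begin{equation}\label{eq:strain}
 \hat{\mathsf e}=\hat\alpha-C_\infty\hat Y,\qquad C_\infty=D|D|^{-2}D^*.
\end{equation}
For a point defect this means $\mathsf e=D\bar u$, where $\bar u$ has the Fourier transform $-|D|^{-2}D^*\hat Y$. Lemma~\ref{lem:fourier} with $\tau=1$ gives the expansion of $\bar u$.

\emph{Leading terms.} We have $(I+\gamma C_\infty)\hat Y=\hat y$. Put $\hat f=\hat y-\gamma\hat\alpha$. Then \eqref{eq:strain} and $D^*\hat\alpha=0$ give the exact relations
\begin{equation}\label{eq:exact}
 \hat Y=\gamma\hat{\mathsf e}+\hat f,\qquad D^*\big[(I+\gamma)\hat{\mathsf e}+\hat f\,\big]=0 .
\end{equation}
For a point defect, $\hat f=\hat y(0)+O(|k|)$. For a dislocation, $\hat f=O(|\log|k||)$ by \eqref{eq:ylead}.

The leading part of $D_\rho(k)$ is $ik\cdot\rho$. By \eqref{eq:alpha}, the leading part of $\hat\alpha_\rho(k)$ is
\[
 -i\,b\,\frac{\det(k^\sharp,\rho)}{k\cdot k^\sharp},\qquad k^\sharp=\sum_{\rho'\in\Rc}(k\cdot\rho')\rho' .
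\]
Both are linear in $\rho$. So the leading part of $\hat{\mathsf e}_\rho$ is $\hat{\mathbf E}(k)\rho$, for a matrix $\hat{\mathbf E}(k)$ that is homogeneous of degree $-\nu$.

For a point defect, $\hat{\mathbf E}=i\hat u\otimes k$, where $\hat u$ is the leading part of the transform of $\bar u$. By \eqref{eq:constants}, the second equation in \eqref{eq:exact} reads $(\CC\hat{\mathbf E})k=Pk$ at leading order. By the Legendre--Hadamard condition its only solution is $\hat u=\widehat{u^P}$.

For a dislocation, the same equation gives $(\CC\hat{\mathbf E})k=0$. The formula for the leading part of $\hat\alpha$ gives $ik_1\hat{\mathbf E}_{\cdot2}-ik_2\hat{\mathbf E}_{\cdot1}=b$. These are the equations \eqref{eq:CLE}.

In both cases, the first equation in \eqref{eq:exact} and \eqref{eq:constants} show that the leading part of $\hat Y_J$ is $\partial_F\av O:\hat{\mathbf E}$. For a point defect there is also an additive constant, whose inverse transform vanishes for $x\ne0$. This identifies the leading terms.
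\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cov}]
The function $\tilde V$ is linear in $J$. So the covariance in the regularised state is minus the $(J_1,J_2)$ entry of the kernel of $\Vc''(0)$. The symbol of $\Vc''(0)$ is $\gamma_1\Lambda_\emptyset$. Propositions~\ref{prop:limit} and~\ref{prop:series} and Lemma~\ref{lem:fourier} give the expansion exactly as above.

For the leading term, let $\hat y$ be the $J_1$-column of $\gamma$, and let $\hat Y=(I+\gamma C_\infty)^{-1}\hat y$. This is the $J_1$-column of the limiting symbol of $\Vc''(0)$. By \eqref{eq:constants} and the symmetry of $\gamma(0)$, we have $\hat y(0)\cdot\bar G=B_1:G$. The computation for a point defect therefore applies with $P=-\beta^{-1}B_1$. It shows that minus the covariance has the leading term $-\beta^{-1}B_2:\nabla u^{B_1}$.
\end{proof}

\end{document}
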